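# Loop-Erased Walks on Planar Networks: the Stability of the Exponent 5/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using minors of a Laplacian twisted around one face, we study the length of loop-erased random walk on arbitrary planar networks. We show that the probabilities with which it uses the various edges obey a universal $\ell^{8/3}$ inequality, whose right hand side involves only the effective resistance. We then prove that the growth exponent on $\mathbb Z^2$ is $5/4$ for every choice of conductances bounded above and below. The conductances need not be periodic, stationary or close to a constant, and the underlying walk need not have a scaling limit.

## 1 Introduction

Run a random walk on $\mathbb Z^2$ until it reaches distance $n$, and erase its loops as they appear. The remaining path has about $n^{5/4}$ steps. This path is also a branch of the uniform spanning tree, so the number $5/4$ governs the intrinsic geometry of that tree.

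A critical exponent is expected not to depend on microscopic details. One version of this principle concerns media which look homogeneous from far away, such as periodic ones. A stronger version is *stability*: multiply each conductance by an arbitrary factor between two positive constants, and ask whether the exponent survives. The new medium may have structure at every scale. For instance, its preferred direction may change from one annulus to the next, so that the walk has no scaling limit.

Some properties of the walk are stable and others are not. Gaussian heat kernel bounds survive, whereas the Hölder exponent of harmonic functions depends on the contrast of the conductances. It is not clear to which class the growth exponent belongs, because its known derivations rest on conformal invariance or on exact lattice computations.

The electric current suggests what to look for. In a rough medium little can be said about the unit current $i_e$ through a given edge, but $\sum_e i_e^2/c_e$ is always the effective resistance. In a homogeneous box of size $n$, the current is of order $n^{-1}$ and the probability $p_e$ that the loop-erased walk uses $e$ is of order $n^{-3/4}$. The scale invariant analogue of the energy is therefore $\sum_e p_e^{8/3}$. We shall see that planarity alone controls this sum.

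## 2 Summary

The exponent $5/4$ was established for the square lattice by Kenyon [Ke1]. Masson [Ma] extended it to translation invariant, bounded, symmetric walks on planar lattices. On the square lattice, estimates up to constants are due to Lawler [La], and sharp asymptotics for $p_e$ to Beneš, Lawler and Viklund [BLV]. Yadin and Yehudayoff [YY] proved convergence to SLE(2) on planar graphs whose walk converges to Brownian motion. As stressed in ref. [CCLS], equality of scaling limits does not by itself give equality of growth exponents. A different universal inequality for spanning trees, with an application to the three dimensional exponent, was found by Cai [Ca]. We know of no earlier determination of the exponent for arbitrary bounded conductances.

Let $G$ be a finite connected planar network with conductances $c_e>0$. Let $T$ be a spanning tree chosen with probability $c(T)/Z$, where $c(T)=\prod_{e\in T}c_e$. The path $\gamma$ joining two vertices $a,b$ in $T$ has the law of the loop-erased walk from $b$ to $a$ (see [LP] for this and other electrical facts). Put $p_e=\mathsf P(e\in\gamma)$, and let $R$ be the effective resistance between $a$ and $b$.

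**All planar networks.** We prove that, if $a$ and $b$ lie on a common face,
$$\sum_e\Big(\frac{p_e^2}{c_e}\Big)^{4/3}\le R^{4/3}.\tag{1}$$
For arbitrary $a,b$ the same holds with $2R$ in place of $R$. If $G$ has $m$ edges, with conductances in $[\Lambda^{-1},\Lambda]$, we also prove that
$$\mathsf E|\gamma|\le C\,H^{1/2}m^{1/8},\tag{2}$$
where $H$ is the mean time taken by the walk to go from $b$ to $a$. Here and below, constants and the symbol $\lesssim$ depend on $\Lambda$ at most.

**Stability on $\mathbb Z^2$.** Give the edges of $\mathbb Z^2$ arbitrary conductances in $[\Lambda^{-1},\Lambda]$. Let $M_n$ be the number of steps in the loop erasure of the walk from $0$ to $\{|x|\ge n\}$. We prove that, for all $n\ge2$,
$$C^{-1}\,n^{5/4}(\log n)^{-9}\le\mathsf E M_n\le C\,n^{5/4}.\tag{3}$$
The growth exponent thus exists and equals $5/4$. We have not been able to remove the logarithm. By Hölder's inequality and (3), the power $4/3$ in (1) cannot be lowered, even at the cost of a constant.

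The proof uses the Laplacian with monodromy $w$ around a face [Fo, Ke2, KW]. As in refs. [Ke1, La], $p_e$ is a minor of this Laplacian evaluated at $w=-1$. We consider all real $w$ at once. For each $w$, moving the face around the network draws a plane figure made of triangles with a common orientation, so that the sum of their areas is a boundary term. These figures are twisted relatives of square tilings, Tutte embeddings and T-graphs [BSST, Tu, KS]. The sums so obtained have exponent $2$ for $w>0$ and $4$ for $w<0$. A logarithmic average over $w$ combines them into their harmonic mean, which is $8/3$.

Section 3 introduces the minors and the average. Section 4 proves (1), (2) and the upper bound in (3). Section 5 adds a third terminal to obtain the lower bound. Appendix A treats the zeros of the minors, using a theorem on cylindrical dimers [Py]. Appendix B contains the geometric estimates on $\mathbb Z^2$.

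## 3 Basics and notations

### 3.1 Twisted Laplacians

We draw the network in a closed disk. Only two or three *terminals* lie on the circle. They are $a,b$ or $a,b,d$, in counterclockwise order from a base point $*$. Each terminal is a leaf attached to a non-terminal vertex. Faces touching the circle are called *sectors*. By pulling the unused leaf inside, a three-terminal network is also a two-terminal one for $(a,b)$ and for $(a,d)$.

Let $v$ be the potential of the unit current from $b$ to $a$, with $v(a)=0$. Thus $0\le v\le R$. For $e=xy$ put $v_e=v(x)+v(y)$.

A *cut* to a face $f$ is a curve from $*$ to a point of $f$, running in the open disk and avoiding the vertices. For an oriented edge, $k(\vec e)$ counts its crossings by the cut, positively from left to right. We extend $k$ additively to paths. Set
$$(\Delta u)(x)=\sum_{\vec e=xy}c_e\big(u(x)-w^{k(\vec e)}u(y)\big)+\mathbf 1_{x=a}\,u(a).$$
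The last term joins $a$ to a ground by a unit conductance. Choosing another cut to $f$ conjugates $\Delta$ by a diagonal matrix of powers of $w$, equal to $1$ at the terminals. We call this a change of gauge.

Write $D=\det\Delta$, $g=\Delta^{-1}$ and
$$[x_1,\dots,x_j\,|\,t_1,\dots,t_j]=D\det\big(g(x_i,t_l)\big),\qquad A(x,t)=[x|t].$$
Up to sign, the bracket is the minor of $\Delta$ with columns $x_i$ and rows $t_l$ deleted. It is a Laurent polynomial in $w$. At $w=1$ we have
$$D=Z,\qquad g(x,a)=1,\qquad g(x,b)=1+v(x).\tag{4}$$
Transposing $\Delta$ changes $w$ into $1/w$. We write $\langle w\rangle=\max(|w|,1/|w|)$. Inequalities will be needed only for almost every real $w$, so we ignore the finitely many zeros of the denominators.

### 3.2 Signs

Expanding the minor into permutations gives the familiar formula (compare [Fm])
$$[x_1,\dots,x_j\,|\,t_1,\dots,t_j]=\sum\operatorname{sgn}(\pi)\prod_i c(\gamma_i)\,w^{k(\gamma_i)}\ \det\Delta\big|_{V\setminus\cup\gamma_i}.\tag{5}$$
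The sum runs over permutations $\pi$ and disjoint simple paths $\gamma_i$ from $x_i$ to $t_{\pi(i)}$.

Suppose that some $x_i$ lies on $f$ and that the $t_l$ are terminals. Then no cycle avoiding the paths surrounds $f$, so the last determinant does not depend on $w$. It is the weight of the forests rooted on the paths, multiplied by $1+R_{\rm eff}(a,\cup\gamma_i)$ because of the ground. This factor equals $1$ if $a$ is among the $t_l$, and is at most $1+R$ if $b$ is. In particular $A(x,t)$ has nonnegative coefficients, and
$$A(x,a)=\sum_Tc(T)\,w^{k(\text{path of }T\text{ from }x\text{ to }a)}.\tag{6}$$

Now let $x\neq y$ lie on $f$. Join them by an edge of $f$ or an arc inside $f$, not crossed by the cut, with the endpoint of the cut on the left as one goes from $x$ to $y$. If the terminal $s$ precedes $t$, then
$$\text{every term of }[x,y\,|\,s,t]\text{ is positive for }w<0.\tag{7}$$
Indeed, the two paths and the arc form a simple curve from $s$ to $t$, with $*$ on its left. The endpoint of the cut is also on its left exactly when $x$ is joined to $s$. Hence $k(\gamma_1)+k(\gamma_2)$ is even exactly when $\pi$ is the identity.

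### 3.3 Moving the cut across an edge

Let $\vec e=xy$ have left face $f$ and right face $f'$. Take a cut to $f$ avoiding $e$. Primed quantities refer to its prolongation across $e$. Put
$$Q=[x,y\,|\,a,b],\qquad \mathbf A(x)=(A(x,a),A(x,b)),\qquad\sigma=c_e(1-w).$$
Adding $e$ to the forests in (5) and using (7), we recover the formula of Kenyon and Lawler,
$$c_e\,Q(-1)=Z\,p_e.\tag{8}$$

Let $\Delta^\circ$ be obtained by adding $\sigma$ to the $(x,y)$ entry of $\Delta$. It agrees with $\Delta'$ except at the entry $(y,x)$. Let $D_x$ and $g_x$ be the determinant and Green function with Dirichlet condition at $x$. Both modifications have rank one:
$$g^\circ(s,t)=g(s,t)-\frac{\sigma D}{D^\circ}g(s,x)g(y,t),\qquad g_x(s,t)=g(s,t)-\frac{D}{D_x}g(s,x)g(x,t).\tag{9}$$
Looking at the deleted columns, we see that $\mathbf A^\circ(x)=\mathbf A'(x)$, $\mathbf A^\circ(y)=\mathbf A(y)$ and $Q^\circ=Q$. Eq. (9) gives $D\mathbf A'(x)=D^\circ\mathbf A(x)-\sigma D_x\mathbf A(y)$. Therefore
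$$\mathbf A(x)\wedge\mathbf A(y)=DQ,\qquad\mathbf A'(x)\wedge\mathbf A(y)=D^\circ Q,\qquad\mathbf A'(x)\wedge\mathbf A(x)=\sigma D_xQ.\tag{10}$$
These identities hold for any pair of terminals.

For $w<0$ the determinants $D,D_x,D^\circ$ are positive, by the following expansion [Fo]. Each is a sum over the choices of one outgoing edge at every vertex. The vertex $a$ may choose the ground, and for $D_x$ the vertex $x$ makes no choice. A term is the product of the chosen conductances times $\prod(1-h)$, taken over the cycles formed, where $h$ is the product of the twisting factors along the cycle.

Here $h\in\{1,w,1/w\}$, since a simple cycle winds at most once around a point. This also holds for $\Delta^\circ$. In that case each cycle sees either the cut or its prolongation, except the cycle of length two on $e$, for which $h=w$. So all terms are nonnegative, and those without cycles are positive.

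### 3.4 A geometric mean

Let $W=C_1C_2$ be the product of two independent standard Cauchy variables, and put
$$\mathsf M(F)=\exp\mathsf E\log|F(W)|.$$
Let $\mathsf M_\pm$ be the same means conditioned on the sign of $W$. They are multiplicative, and $\mathsf M^2=\mathsf M_+\mathsf M_-$. By Jensen's inequality, $\sum_i\mathsf M_\pm(F_i)\le\mathsf M_\pm(\sum_i|F_i|)$. Both $\mathsf M_\pm(\langle w\rangle)$ and $\mathsf M_+(1/(1-w))$ are finite.

Poisson's formula reads $\mathsf E\log|C_1-\zeta|=\log\max|\zeta\pm i|$. Applied twice, it gives
$$\mathsf E\log|W-r|\ge\mathsf E\log|iC_2-r|=\log\max|r\pm1|,$$
with equality for real $r$. Hence, for every Laurent polynomial $P$,
$$\mathsf M(P)\ge\max|P(\pm1)|,\tag{11}$$
with equality if the zeros of $P$ are real and lie on one side of $0$.

For an oriented edge, let $\|A\|$ be the largest modulus of the entries of $\mathbf A(x),\mathbf A(y),\mathbf A'(x)$. In Appendix A we deduce from the equality case that
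$$\mathsf M(\|A\|)\lesssim Z(1+v_e).\tag{12}$$

## 4 Two terminals and the upper bound

To each oriented edge $\vec e=xy$ we attach the function
$$N_{\vec e}(w)=\frac{c_e\,Q^2\,|A(a,x)|}{\|A\|^3}.$$
We bound its sum by computing areas in two figures.

### 4.1 Negative monodromy

To a face $f$ associate the point $\Phi_f=(g(a,a),g(a,b))$, computed with a cut to $f$. To a vertex $x$ associate $\Phi_x=(g_x(a,a),g_x(a,b))$, computed with a cut to any face at $x$. The choice of this face is immaterial, because crossing an edge at $x$ changes only the row and column of $x$. Define $\Phi^\circ$ similarly from $g^\circ$. All these points are gauge invariant, and (9) gives
$$\Phi_x-\Phi_f=-\frac{A(a,x)}{DD_x}\mathbf A(x),\qquad\Phi^\circ-\Phi_f=-\frac{\sigma A(a,x)}{DD^\circ}\mathbf A(y).\tag{13}$$

Thus $\Phi^\circ$ is aligned with $\Phi_f$ and $\Phi_y$. The reversed edge yields the same point $\Phi^\circ$, which is therefore aligned with $\Phi_{f'}$ and $\Phi_x$ too. So the signed area of the quadrilateral $\Phi_f\Phi_x\Phi_{f'}\Phi_y$ is the sum of those of $\Phi_f\Phi_x\Phi^\circ$ and $\Phi_{f'}\Phi_y\Phi^\circ$. This is one triangle for each orientation of $e$. By (10) and (13), twice the area of the first is $\sigma A(a,x)^2Q/(DD_xD^\circ)$.

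When we sum over the edges, all sides cancel except the four at the terminals. These join the points of the sector containing $*$, of $a$, of the other sector and of $b$. The four points are $(1,1)$, $(0,0)$, $(1,w)$ and $(R/(1+R),0)$. Hence
$$\sum_{\vec e}\frac{c_e\,A(a,x)^2\,Q}{D\,D_x\,D^\circ}=\frac R{1+R}\le1.\tag{14}$$

For $w<0$ every term is nonnegative. By (10), each of $DQ$, $D^\circ Q$ and $c_eD_xQ$ is at most $2\|A\|^2$. We conclude that
$$\sum_{\vec e}N_{\vec e}(w)^2\le8\qquad(w<0).\tag{15}$$

### 4.2 Positive monodromy

Let $\Sigma$ be the simplex of probability vectors in $\mathbb R^3$. We measure the signed area of a triangle in $\Sigma$ by the determinant of its vertices, so that $\Sigma$ has area one.

For a vertex $x$ on a face $f$, consider
$$\Psi(f,x)=\big(\mathbf A(x),\tilde A(x)\big),\qquad\tilde A(x)=[a,x\,|\,a,b]=\Phi_f\wedge\mathbf A(x)=\Phi_x\wedge\mathbf A(x).$$
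The last equality follows from (13). For $w>0$, eq. (5) shows that $A(x,a)>0$ and $0\le\tilde A(x)\le A(x,b)$. Dividing $\Psi(f,x)$ by the sum of its entries thus gives a gauge invariant point of $\Sigma$. By the two expressions for $\tilde A$, the points attached to one face are aligned, and so are the points attached to one vertex.

To $\vec e$ associate the triangle with vertices $(f,x),(f,y),(f',x)$. To compute its determinant, subtract $\Phi_f\wedge{}$(the first two entries) from each third entry. The third entries become $0$, $0$ and $(\Phi_x-\Phi_f)\wedge\mathbf A'(x)$. Eqs. (10) and (13) then give
$$\det\big(\Psi(f,x),\Psi(f,y),\Psi(f',x)\big)=c_e(1-w)\,Q^2A(a,x).$$
All the triangles therefore have the same orientation, and each has area at least $|1-w|N_{\vec e}/27$.

The side joining $(f,y)$ to $(f',x)$ cancels with a side of the triangle of the reversed edge. The remaining sides run around the faces and the vertices, where the points are aligned. The total signed area is thus that of the quadrilateral formed by the four pairs (sector, terminal). Its modulus is at most $2$. Hence
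$$\sum_{\vec e}N_{\vec e}(w)\le\frac{54}{|1-w|}\qquad(w>0).\tag{16}$$

### 4.3 Proof of the universal inequality

Eqs. (4), (8), (11) and (12) give $\mathsf M(N_{\vec e})\gtrsim p_e^2/\big(c_e(1+v_e)^3\big)$. On the other hand, Hölder's inequality and (15), (16) give
$$\sum_{\vec e}\mathsf M(N_{\vec e})^{4/3}\le\Big(\sum_{\vec e}\mathsf M_+(N_{\vec e})\Big)^{2/3}\Big(\sum_{\vec e}\mathsf M_-(N_{\vec e}^2)\Big)^{1/3}\lesssim1.$$

Now take any planar network with $a,b$ on a common face. Multiply its conductances by $\lambda>0$, and attach leaves of unit conductance at $a$ and $b$ to serve as terminals. This preserves $p_e$ and changes $v$ into $1+v/\lambda$. We obtain, with an absolute constant,
$$\sum_{e:\ v_e\le\lambda}\Big(\frac{p_e^2}{c_e}\Big)^{4/3}\le C\lambda^{4/3}.\tag{17}$$

The choice $\lambda=2R$ bounds $F(G)=\sum_e\big(p_e^2/(c_eR)\big)^{4/3}$ by an absolute constant. The tensor power trick removes this constant. Replace every edge $e$ by a copy of $(G,a,b)$ with conductances multiplied by $c_eR$. The new network is planar, its terminals lie on a common face, and its resistance is $R$.

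In its spanning tree, the set of copies whose two terminals are connected internally has the law of $T$. Given this set, the restriction to each such copy again has the law of $T$. The edge $e'$ of the copy $e$ is therefore used with probability $p_ep_{e'}$, and $F$ is replaced by $F^2$. Iteration forces $F(G)\le1$, which is (1).

For (2), recall that $H=\sum_ec_ev_e$. The number of edges with $\lambda/2<v_e\le\lambda$ is $\lesssim\min(m,H/\lambda)$. By (17) and Hölder's inequality, these edges contribute $\lesssim\lambda^{1/2}\min(m,H/\lambda)^{5/8}$ to $\mathsf E|\gamma|$. Edges with $v_e=0$ contribute nothing, again by (17). Summing over dyadic $\lambda$ gives (2).

### 4.4 Cutting along a dual branch

Suppose that $a$ and $b$ have no common face. Fix a face at each of them, and let $\xi$ be the path joining these faces in the tree dual to $T$. Given $\xi$, the tree $T$ is the weighted spanning tree of the network $G_\xi$ obtained by deleting the edges crossed by $\xi$. In $G_\xi$ the vertices $a,b$ have a common face. We claim that
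$$\mathsf E R_\xi\le2R,\qquad\mathsf E H_\xi\le2H.\tag{18}$$

The quantity $Zv(x)$ is the weight of the spanning forests with two trees, one containing $a$ and the other containing $b$ and $x$. Also $\mathsf P(\xi)=Z(G_\xi)/Z$. Hence $Z\,\mathsf Ev_\xi(x)$ counts each such forest once for every simple path joining the two faces in its dual. This dual has a single cycle, so there are at most two such paths. Thus $\mathsf Ev_\xi(x)\le2v(x)$, which gives (18).

Apply (1) and (2) in $G_\xi$ and average, using Minkowski's inequality in $\ell^{8/3}$ for the first and the concavity of the square root for both. This proves the general statements.

On $\mathbb Z^2$, identify the set $\{|x|\ge n\}$ to a single vertex $\partial$. Then $m\lesssim n^2$, and $H\lesssim n^2$ by the Gaussian bounds of ref. [De]. The upper bound in (3) follows.

## 5 Three terminals and the lower bound

We now compare $p_e$ with a Jacobian, whose size can be estimated by elliptic regularity. Superscripts $ab$, $ad$, $bd$ indicate the pair of terminals, and $R$ still refers to $(a,b)$.

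A *regular corner* consists of three counterclockwise consecutive vertices $x_1,x_2,x_3$ of a quadrilateral face $x_1x_2x_3x_4$ that is not a sector. We require its four vertices to have degree at most four, with all incident conductances in $[\Lambda^{-1},\Lambda]$. For such a corner and $0<\varepsilon\le1$, put
$$J=\big|\det\big(1,v^{ab}(x_i),v^{ad}(x_i)\big)_{i\le3}\big|,\qquad P^{st}=p^{st}_{x_1x_2}+p^{st}_{x_2x_3},\qquad P_\varepsilon=P^{ab}+\varepsilon P^{ad}.$$
We shall prove that
$$\sum_{\text{regular corners, }J\ne0}\frac{\varepsilon^2J^2}{P_\varepsilon^{8/3}}\lesssim(1+R)^4.\tag{19}$$

Parts of the network hanging from a cut vertex and containing no terminal have constant potentials and carry no path between terminals. We remove them, and so assume that the union of the network and the circle is 2-connected. The three arcs of the circle count below as sides of the sectors.

### 5.1 A third area

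Let $w<0$. From now on we multiply the column $d$ of $g$ by $\varepsilon$, including inside brackets. Write $U(x)=(A(x,a),A(x,b),A(x,d))$. Let $U\wedge U'$ denote the vector of the three $2\times2$ minors, in the order $ab,ad,bd$. Then $U(x)\wedge U(y)=D\,\mathbf Q(x,y)$, where $\mathbf Q(x,y)$ lists the three brackets $[x,y|s,t]$.

In the situation of (7), $\mathbf Q(x,y)$ has nonnegative entries. It is nonzero by Menger's theorem. Normalizing it, we attach a point $\Pi(e)\in\Sigma$ to every edge and to each of the three arcs. This point depends neither on the gauge nor on the orientation of $e$.

We need an elementary fact. Suppose that vectors $U_1,\dots,U_q$ satisfy $U_i\wedge U_j=m_{ij}\Pi_{ij}$ for all $i<j$, with $m_{ij}>0$ and $\Pi_{ij}\in\Sigma$. Then the polygon $\Pi_{12}\Pi_{23}\cdots\Pi_{q-1,q}\Pi_{1q}$ has signed area
$$-\sum_{i=2}^{q-1}\frac{\det(U_1,U_i,U_{i+1})^2}{m_{1i}\,m_{i,i+1}\,m_{1,i+1}}.\tag{20}$$
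For $q=3$ this is the identity $\det(U_1\wedge U_2,U_1\wedge U_3,U_2\wedge U_3)=\det(U_1,U_2,U_3)^2$. In general, points $\Pi_{ij}$ with a common index are aligned. We may therefore split off the triangle $\Pi_{12}\Pi_{23}\Pi_{13}$ and use induction.

This applies to the points $\Pi(e)$ around a face. List its vertices $x_1,\dots,x_q$ counterclockwise, let the cut enter through the side $x_qx_1$, and take $U_i=U(x_i)$. The hypothesis is (7).

It also applies around a non-terminal vertex $x$. List its faces $f_1,\dots,f_q$ counterclockwise. Prolong a cut successively through them, and let $U_i$ be the resulting values of $U(x)$. By the last identity in (10), the vertices of the polygon are the points $\Pi(e)$ for the edges at $x$.

To check the hypothesis for $i<j$, split $x$ into $x'$ and $x''$, giving $x''$ the edges between $f_i$ and $f_j$. Join $x'$ to $x''$ by an edge of conductance $\kappa$, which has $f_j$ on its left and $f_i$ on its right. The graph remains 2-connected. Passing between these two faces across the new edge, rather than around $x''$, changes the gauge at $x''$ only. Apply the last identity in (10) to the new edge, divide by $\kappa^2$ and let $\kappa\to\infty$. This gives
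$$U_i\wedge U_j=(1-w)D_x\,\mathbf Q(x',x'').$$
The last factor does not depend on $\kappa$, and is nonnegative and nonzero, as required.

All these polygons thus have nonpositive area. In their sum, each side occurs once around a face and once, reversed, around a vertex, except for the six sides at the terminals. These form a hexagon with vertices in $\Sigma$, whose signed area has modulus at most $4$.

For a regular corner, let the cut enter through $x_4x_1$ and put
$$S=[x_1,x_2,x_3\,|\,a,b,d],\qquad Q_{ij}^{st}=[x_i,x_j\,|\,s,t],\qquad\|Q\|=\max_{i<j\le3,\ s,t}|Q^{st}_{ij}|.$$
Then $\det(U_1,U_2,U_3)=D^2S$ and $m_{ij}\le3D\|Q\|$. Keep the first term of (20), and recall that a face has at most four regular corners. We obtain
$$\sum_{\text{regular corners}}\frac{S^2D}{\|Q\|^3}\lesssim1\qquad(w<0).\tag{21}$$

### 5.2 Proof of the Jacobian inequality

Among the four polynomials $Q^{ab}_{12},Q^{ab}_{23},Q^{ad}_{12},Q^{ad}_{23}$, let $Q_0$ be one with the largest value at $-1$. Let $x\in\{x_1,x_2\}$ be the tail of its edge. Define
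$$\Xi(w)=\frac{S^6\,A(a,x)^2\,|Q_0|}{\|Q\|^9}.$$

**The mean of $\Xi$.** By (4) and (8), $|S(1)|=\varepsilon ZJ$ and $Q_0(-1)\gtrsim ZP_\varepsilon$. Appendix A shows that
$$\mathsf M(\|Q\|)\lesssim\|Q\|(-1).\tag{22}$$
A forest with two trees that separates $x_1$ from $x_3$ separates $x_2$ from one of them. Moreover $P^{bd}\le P^{ab}+P^{ad}$. Taking into account the ground factor in (5), we get $\|Q\|(-1)\lesssim(1+R)ZP_\varepsilon$. Eq. (11) now yields
$$\mathsf M(\Xi)^{1/3}\gtrsim\frac{\varepsilon^2J^2}{(1+R)^3P_\varepsilon^{8/3}}.\tag{23}$$

**Negative $w$.** At a regular corner, $D_x$ and $D^\circ$ are $\lesssim\langle w\rangle^4D$. To see this, take a nonzero term in the expansion of Section 3.3, and redirect the four vertices of the face so that they point counterclockwise around it. The result is a term of $D$. We have destroyed at most four cycles, each of weight at most $2\langle w\rangle$, and created one of weight at least $1$. The conductances change by a bounded factor, and the map has bounded multiplicity.

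Eq. (14), for the pairs $(a,b)$ and $(a,d)$, therefore gives $\sum A(a,x)^2Q_0/D^3\lesssim\langle w\rangle^8$. Since
$$\Xi=\Big(\frac{S^2D}{\|Q\|^3}\Big)^3\,\frac{A(a,x)^2Q_0}{D^3},$$
Hölder's inequality and (21) give $\sum\Xi^{1/4}\lesssim\langle w\rangle^2$.

**Positive $w$.** Sylvester's identity reads
$$A(x_2,a)\,S=\pm\big(Q_{12}^{ab}Q_{23}^{ad}-Q_{12}^{ad}Q_{23}^{ab}\big).$$
With $\bar Q=\max(|Q^{ab}_{12}|,|Q^{ab}_{23}|)\le\|Q\|$, it implies $\Xi^{1/2}\le8\bar Q^2A(a,x)/A(x_2,a)^3$.

The exponent of $w$ in (6) changes by at most one under each of three operations: moving the starting point along a side of the corner, replacing $a$ by $b$, or prolonging the cut across one edge. For the first two, the difference is the value of $k$ on a simple cycle or on a simple path between terminals. Hence $A(a,x_1)$ and $A(a,x_2)$ agree within a factor $\langle w\rangle$. Also $\|A\|\le(1+R)\langle w\rangle^3A(x_2,a)$ for both sides of the corner. Consequently
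$$\Xi^{1/2}\lesssim(1+R)^3\langle w\rangle^{10}\,(N_{x_1x_2}+N_{x_2x_3}),$$
and (16) gives $\sum\Xi^{1/2}\lesssim(1+R)^3\langle w\rangle^{10}/|1-w|$.

Combining the two signs of $w$,
$$\sum\mathsf M(\Xi)^{1/3}\le\Big(\sum\mathsf M_+(\Xi^{1/2})\Big)^{1/3}\Big(\sum\mathsf M_-(\Xi^{1/4})\Big)^{2/3}\lesssim1+R.$$
Together with (23), this proves (19).

### 5.3 The growth exponent on $\mathbb Z^2$

We may assume that $n$ is large. Condition on a dual branch $\xi$ as in Section 4.4, for the vertices $\partial$ and $0$. Attach leaves $a,b$ of unit conductance to them in their common face. The resistance between $\partial$ and $0$ in the original network is $\lesssim\log n$. So by (18), with probability at least $1/2$, we have $R_\xi\le L$, where $L=C_0\log n$. Fix such a $\xi$.

In Appendix B we show that one can attach a third leaf $d$ and find a box $B$ of radius $r\gtrsim n/L$, with two properties:

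- there is a set $\mathcal G$ of regular corners in $B$, with $|\mathcal G|\asymp r^2$, on which $J\gtrsim r^{-2}$;
- $v^{ad}\lesssim L$ on the doubled box $2B$.

By (19), $\sum_{\mathcal G}P_\varepsilon^{-8/3}\lesssim\varepsilon^{-2}L^4r^4$. Jensen's inequality turns this into
$$\sum_{\mathcal G}\big(P^{ab}+\varepsilon P^{ad}\big)\gtrsim\varepsilon^{3/4}L^{-3/2}r^{5/4}.$$
By (17) for the pair $(a,d)$ and Hölder's inequality, $\sum_{\mathcal G}P^{ad}\lesssim L^{1/2}r^{5/4}$.

Take $\varepsilon$ to be a small constant times $L^{-8}$. The term in $P^{ad}$ is then absorbed by the right hand side, and we are left with
$$\mathsf E[M_n\mid\xi]\gtrsim\sum_{\mathcal G}P^{ab}\gtrsim L^{-15/2}r^{5/4}\gtrsim L^{-35/4}n^{5/4}.$$
This proves the lower bound in (3).

## A Zeros of the minors

We use the following result.

> For a finite bipartite graph embedded in an annulus, with nonnegative edge weights, the generating polynomial of perfect matchings counted by their flux through a cut joining the two boundaries either vanishes or has only real zeros.

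Pylyavskyy [Py, Theorem 1.1] proves that its coefficients form a Pólya frequency sequence, and this is equivalent to the reality of the zeros [ASW]. For the full determinant of a twisted Laplacian, a corresponding statement is in ref. [Ke2].

**From dimers to brackets.** Consider a planar network with $a$ on the outer face and a cut to a bounded face $f$. Let $X$ be a set of vertices of $f$, and $Y$ a set of vertices of the outer face, with $|X|=|Y|$. We claim that $[X|Y]$ either vanishes or has only real zeros.

Represent the ground by a leaf $o$ attached to $a$. Then $[X|Y]$ vanishes at $w\ne0$ exactly when some nonzero function $u$ vanishes on $X\cup\{o\}$ and is twisted harmonic off $Y\cup\{o\}$. Draw the network in a disk whose circle it touches exactly at $Y\cup\{o\}$.

Form Temperley's bipartite graph [KPW]. Its white vertices are the edges. Its black vertices are the vertices and the faces, sectors included. Each edge $e=xy$ is joined to $y$, $x$, its left face and its right face, with respective weights $c_e,-c_e,1,-1$. Multiply each weight by $w^k$, where $k$ is computed along the half-edge from white to black. Delete the black vertices in $X\cup\{o,f\}$. By Euler's formula, the resulting matrix $K(w)$ is square.

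A vector in its kernel is a function $u$, vanishing on $X\cup\{o\}$, together with a harmonic conjugate $u^*$ vanishing at $f$. Lift everything to the universal cover of the disk punctured in $f$, where $f$ lifts to a single face. A conjugate exists exactly when $u$ is harmonic at the vertices off the circle. The condition $u^*(f)=0$ determines it, and forces it to have the same monodromy as $u$. Thus $\det K$ and $[X|Y]$ have the same nonzero zeros.

The bounded faces of Temperley's graph are quadrilaterals, and the product of the signs around each is $-1$. By Kasteleyn's lemma [Ka], two matchings that differ along one cycle have relative sign $(-1)^j$, where $j$ is the number of deleted vertices enclosed. Here $j=|X|+1$ if the cycle surrounds $f$, and $j=0$ otherwise. So $\det K(w)$ is, up to sign, the generating polynomial of matchings evaluated at $(-1)^{|X|+1}w$. The claim follows.

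**Convex combinations.** Add a new vertex joined to two old ones by uncrossed edges of conductances $(1-s)\eta$ and $s\eta$. As $\eta\to0$, we have $D/\eta\to D_{\rm old}$, and the new row and column of $g$ converge, off the diagonal, to the convex combinations of the two old ones. By Hurwitz's theorem, the reality of the zeros passes to this limit. We perform this operation along sides of $f$, and along arcs of the circle not containing $*$.

For (12), first replace $e$ by two parallel edges. The left one has conductance $sc_e$ and is crossed by the cut, which ends between the two. This replaces $\mathbf A$ by $(1-s)\mathbf A+s\mathbf A'$ at both $x$ and $y$. Then combine the rows $x,y$ and the columns $a,b$. We obtain a family $F_{\mathbf s}(w)$ indexed by $\mathbf s\in[0,1]^3$. Its members have real zeros and nonnegative coefficients. By (4) and the equality case of (11), $\mathsf M(F_{\mathbf s})\le Z(1+v_e)$.

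For (22), use two rows, combining $x_1,x_2$ and $x_2,x_3$, and two columns, combining $a,b$ and $b,d$. The factor $\varepsilon$ only rescales and reparametrizes the last combination. The resulting $2\times2$ brackets $F_{\mathbf s}$, with $\mathbf s\in[0,1]^4$, are convex combinations of the $Q_{ij}^{st}$ and of $0$. Their zeros are real, and by (7) they are not negative. Hence $\mathsf M(F_{\mathbf s})\le\|Q\|(-1)$.

In both cases $F_{\mathbf s}$ is affine in each coordinate of $\mathbf s$, and all the polynomials we want occur at vertices of the cube. A real affine function $\phi$ on $[0,1]$ satisfies $\int_0^1\log|\phi|\ge\log\max|\phi|-2$. Iterating, for each real $w$,
$$\log\max_{\mathbf s}|F_{\mathbf s}(w)|\le8+\int\log|F_{\mathbf s}(w)|\,d\mathbf s.$$
Averaging over $w=W$ proves (12) and (22).

## B Geometry of the slit domain

We identify faces of $\mathbb Z^2$ with their centers, and write $B(z,r)$ for the square box of radius $r$. The *dual walk* has conductances $1/c_e$ and is stopped on $\xi$. We use two standard estimates for uniformly elliptic conductances.

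*Crossing estimate.* There is $K\geq 2$ with the following property. If $r\ge1$, $B(z,r)$ meets $\xi$ and $B(z,Kr)\subset B(0,n/2)$, then the dual walk crosses $B(z,Kr)\setminus B(z,r)$, in either direction, with probability less than $1/10$. Indeed $\xi$ crosses this annulus. By the Gaussian bounds [De], the walk closes a circuit in each dyadic annulus with probability bounded below.

*Caccioppoli and Meyers estimates.* There is $\eta>0$ such that, if $h$ is harmonic in $2B$ and $B$ has radius $r$, then
$$\sum_B|\nabla h|^2\lesssim(\operatorname{osc}_{2B}h)^2,\qquad\sum_B|\nabla h|^{2+2\eta}\lesssim r^{-2\eta}(\operatorname{osc}_{2B}h)^{2+2\eta}.\tag{24}$$
See [AKM, Appendix C]. On the lattice one applies Gehring's lemma to the piecewise constant extension of $|\nabla h|$, for which the reverse Hölder inequality is automatic at bounded scales.

**A face far from the slit.** Let $\theta$ be the probability that the dual walk ends in the sector containing $*$. Its increments give the unit current between $b$ and $a$, whose energy is at most $L$. If we set $\theta=0$ on $\xi$, this remains true modulo $1$ across all edges, the deleted ones carrying no current.

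Put $\delta=1/(40K^2)$ and $s=\lfloor\delta'n/L\rfloor$, with $\delta'$ small. Consider dual square circuits around the origin, with radii between $\delta n$ and $2\delta n$, spaced $5s$ apart. The total current through each is $1$. So each contains a step across which $\theta$ passes the value $1/2$ modulo $1$. The boxes of radius $2s$ around these steps are disjoint, so one of them, $B(z,2s)$, has energy $\lesssim\delta'$.

By the Cauchy–Schwarz inequality, some square circuit around $z$, with radius between $s$ and $2s$, has total absolute current $\lesssim\sqrt{\delta'}$. Inside this circuit $\theta$ has a real lift, harmonic off $\xi$ and constant along each piece of $\xi$. Every such piece reaches the circuit. By the maximum principle, the lift has oscillation $\lesssim\sqrt{\delta'}$. For $\delta'$ small, $\theta$ therefore lies in $[0.4,0.6]$ throughout $B(z,s)$, which consequently misses $\xi$. The distance $\rho$ from $z$ to $\xi$ satisfies $s\le\rho\le3\delta n$.

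By the crossing estimate, for $n$ large the walk from $z$ exits through any given boundary edge with probability less than $1/10$. We can thus attach a leaf $d$ which splits the sector containing $*$ so that each of the three sectors is reached from $z$ with probability at least $1/10$. We place $*$ between $d$ and $a$. Let $\Theta(f)\in\Sigma$ be the exit distribution from a face $f$, the sectors being sent to the vertices of $\Sigma$.

**Central vertices.** Call a vertex *central* if, for each $i$, some face at that vertex has $\Theta_i\ge1/10$. We claim that a central vertex $x$ lies in $B(z,2K^2\rho)$, at distance more than $\rho'=\rho/(3K^2)$ from $\xi$.

If $x\notin B(z,2K^2\rho)$, the crossing estimate provides dual paths from the faces at $x$ to all three sectors which avoid $B(z,K\rho)$. It also provides three such paths from $z$ which stay inside this box. If instead $x\in B(z,2K^2\rho)$ is within distance $\rho'$ of $\xi$, it provides three paths from the faces at $x$ inside $B(x,K\rho')$, and three from $z$ avoiding that box.

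In both cases, two disjoint connected sets are each adjacent to all three sectors. Together with the exterior of the disk, they give a planar drawing of $K_{3,3}$, which is impossible. This proves the claim.

**The Jacobian.** For each non-terminal vertex, form the polygon of the points $\Theta(f)$ over its faces. The sides of these polygons cancel, except for the three sides of $\Sigma$. By counting winding numbers, their convex hulls cover $\Sigma$. The hull of a non-central vertex misses $\{\min_i\Theta_i\ge1/10\}$. So the hulls of the central vertices have total area bounded below.

A central vertex has four faces, and its hull is covered by the four triangles formed by three consecutive ones. The increments of two coordinates of $\Theta$ are, up to sign, the currents of $v^{ab}$ and $v^{ad}$. The area of each triangle is therefore comparable to $J$ at the corresponding corner.

By the claim, the central vertices are covered by boundedly many boxes of radius $r=\rho/(10K^2)$ whose doubles miss $\xi$. In one of these boxes $B$ we have $\sum_BJ\gtrsim1$. By (24), $\sum_BJ^{1+\eta}\lesssim r^{-2\eta}$. Hölder's inequality then shows that $J\gtrsim r^{-2}$ at $\gtrsim r^2$ corners of $B$. This is the first property used in Section 5.3.

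**The potential.** The Cauchy–Schwarz inequality and (24) give $\sum_BJ\lesssim\operatorname{osc}_{2B}\theta$. So this oscillation is bounded below. Decompose the unit current from $b$ to $a$ into weighted simple paths following its direction. The difference of $\theta$ between two faces is at most the weight of the paths separating them. The paths meeting $2B$ thus have total weight $\gtrsim1$.

Their final portions form a flow from $2B$ to $a$, of strength $\gtrsim1$ and energy at most $L$. Any two vertices of $2B$ are joined inside $2B$ by a unit flow of energy $\lesssim\log n$. Thomson's principle now gives $R_{\rm eff}(a,x)\lesssim L$ for all $x\in2B$. Since $v^{ad}(x)\le R_{\rm eff}(a,x)$, the second property follows.
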